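# Minimum Degree Steiner Forest: $(1+\epsilon,\,O(1/\epsilon^2))$-Approximation in Near-Linear Time

Claude

*Autonomous unpublished manuscript*

**Abstract.** Given a graph and $q$ pairs of nodes, the minimum degree Steiner forest problem asks for a forest that connects every pair and has the smallest possible maximum degree $\Delta^\star$. Iterated LP rounding achieves degree $\Delta^\star+3$ in polynomial time [LS13]. A constant-factor approximation in near-linear time was recently found for spanning trees [BFSW26a]. To our knowledge, none was known for Steiner forests, or even for Steiner trees.

We give a deterministic algorithm that finds a Steiner forest of maximum degree $(1+\epsilon)\Delta^\star+O(1/\epsilon^2)$ in $\tilde O(m/\epsilon+q)$ time.

The same algorithm handles non-uniform degree bounds and runs online. Given feasible degree bounds, it stays within a constant factor of them while deleting only $O(1)$ edges per arriving pair, amortized.

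## 1 Introduction

An instance of the *minimum degree Steiner forest* (MDSF) problem consists of a connected undirected graph $G=(V,E)$, with $n$ nodes and $m$ edges, and $q$ *demands*, each a pair of distinct nodes. A *Steiner forest* is an acyclic edge set that connects the two nodes of every demand. The optimum value is
$$\Delta^\star:=\min_{F:\ \text{Steiner forest}}\ \max_{v\in V}\deg_F(v).$$
Steiner trees and spanning trees are special cases, so the problem is NP-hard.

Good approximations have long been available, but they are slow. For Steiner trees, Fürer and Raghavachari [FR94] obtain degree $\Delta^\star+1$ in $\tilde O(mq)$ time. For Steiner forests, local search gives $(1+\epsilon)\Delta^\star+O(\log_{1+\epsilon}n)$ in quasi-polynomial time [KKRR04]. The published constant-factor algorithms that we know of use iterated LP rounding, which gives $2\Delta^\star+3$ [LNSS09] and $\Delta^\star+3$ [LS13].

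Work on fast algorithms has concentrated on spanning trees [DHZ20, CQT21, BFW26]. Bhattacharya, Farokhnejad, Saranurak and Wang [BFSW26a] recently reached degree $\lceil(1+\epsilon)\Delta^\star\rceil+1$ in $\tilde O(m/\epsilon^2)$ time. A footnote in their follow-up paper [BFSW26b] suggests, without proof, that such algorithms likely extend to Steiner trees. Forests pose additional obstacles, described below. This leaves open whether MDSF has a constant-factor approximation in near-linear time.

**Our Results.** We show that it does, with a multiplicative factor arbitrarily close to one.

**Theorem 1.1.** *There is a deterministic algorithm that, given an MDSF instance and $\epsilon\in(0,1]$, returns a Steiner forest of maximum degree at most $(1+\epsilon)\Delta^\star+O(1/\epsilon^2)$ in $\tilde O(m/\epsilon+q)$ time.*

Taking $\epsilon=1$ gives degree $O(\Delta^\star)$ in near-linear time. Even for spanning trees, the theorem improves the dependence on $\epsilon$ in the running time of [BFSW26a], at the price of a larger additive term.

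The algorithm can also receive the demands one at a time. Call a function $b:V\to\mathbb Z_{\ge1}$ *feasible* if some Steiner forest has degree at most $b(v)$ at every node $v$.

**Theorem 1.2.** *There is a deterministic online algorithm that is given $G$, $\epsilon\in(0,1]$, and bounds $b$ that are feasible for the whole demand sequence. After each arrival, it holds a Steiner forest $F$ for the demands seen so far with*
$$\deg_F(v)\le(1+\epsilon)\,b(v)+O(1/\epsilon^3)\qquad\text{for all }v\in V.$$
*The additive term is $O(1/\epsilon^2)$ when $b$ is uniform. The first $q$ arrivals cause $O(q/\epsilon^2)$ edge deletions and take $\tilde O(m/\epsilon+q)$ time in total.*

If edges may never be deleted, the best online competitive ratio is $\Theta(\log n)$ [DEHL16]. Table 1 compares our bound with earlier ones.

| | Problem | Maximum degree | Time |
|---|---|---|---|
| [DHZ20] | spanning tree | $(1+\epsilon)\Delta^\star+O(\epsilon^{-2}\log n)$ | $\tilde O(m/\epsilon^7)$ |
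| [BFSW26a] | spanning tree | $\lceil(1+\epsilon)\Delta^\star\rceil+1$ | $\tilde O(m/\epsilon^2)$ |
| [FR94] | Steiner tree | $\Delta^\star+1$ | $\tilde O(mq)$ |
| [KKRR04] | Steiner forest | $(1+\epsilon)\Delta^\star+O(\log_{1+\epsilon}n)$ | quasi-polynomial |
| [DEHL16] | Steiner forest | $O(\Delta^\star\log n)$ | polynomial, online |
| [LNSS09] | Steiner forest | $2\Delta^\star+3$ | polynomial, LP |
| [LS13] | Steiner forest | $\Delta^\star+3$ | polynomial, LP |
| **This paper** | Steiner forest | $(1+\epsilon)\Delta^\star+O(1/\epsilon^2)$ | $\tilde O(m/\epsilon+q)$ |

*Table 1: Algorithms for low-degree trees and forests.*

**Broader Context.** Chekuri, Quanrud and Torres [CQT21], studying constrained spanning trees, asked for fast algorithms whose guarantees are comparable to those of iterated rounding. Theorem 1.1 provides one for the degree objective in Steiner forest. It does not subsume the LP methods: they have a smaller additive error, and they also approximate edge costs, which we do not consider.

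**Our Unified Framework.** Both theorems come from one algorithm, whose analysis resembles that of [BFSW26a] and borrows its terminology. In that work, nodes carry *levels* that never decrease, and a failed search is paid for by raising a level. The analysis is carried out in hindsight. It follows *tails*, which are pieces of the forest that hang from a blocked node by one edge, and it keeps only the *stable* tails that no later operation spoils. Each operation spoils few tails, while the optimal solution must leave the stable ones through blocked nodes. This forces geometric expansion from one layer of blocked nodes to the next.

Two things go wrong for forests. First, a reconnecting path may have to cross many other trees, each serving its own demands. The path needs two free slots in each of them, whereas the reducible regions of [FR94, BFSW26a] supply only one. Second, rerouting one edge can make many other edges useless, so one operation may spoil many tails.

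We therefore give up reducible regions. A path may overload the nodes it crosses, and overloaded nodes shed edges toward lower levels. This is the push–relabel approach of Chaudhuri, Rao, Riesenfeld and Talwar [CRRT09], who obtained degree $2\Delta^\star+o(\Delta^\star)$ for minimum-degree minimum spanning trees in polynomial time. We control the resulting cascades with three rules.

1. New paths are taken from a minimum spanning tree in which the current forest edges are free. An edge that has been found to be a bottleneck then remains one.
2. A useless edge is deleted only when an endpoint is overloaded. The load caused by crossing other trees can then be charged to the drop in the number of trees.
3. A node of level $t$ detaches only branches whose levels are all below $t-g$, where $g=\Theta(\epsilon^{-1}\log(2/\epsilon))$. Cascades then multiply only once every $g$ levels, which is slower than the expansion.

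Routing an arriving demand along a bottleneck path resembles the greedy rule of [DEHL16]. A dynamic minimum spanning tree under increasing weights was also used in [CQT21].

**Roadmap.** Part I states the core theorem, derives Theorems 1.1 and 1.2 from it, and describes the algorithm. Part II proves the core theorem.

# Part I: The Algorithm

## 2 Notations and Preliminaries

The graph $G$ is simple, and $\tilde O(\cdot)$ hides factors polylogarithmic in $n$ and $1/\epsilon$. We identify an edge set with the spanning subgraph it defines, so an isolated node counts as a tree. For $h:V\to\mathbb R$ and $U\subseteq V$, we write $h(U):=\sum_{v\in U}h(v)$. An edge is a **bridge** of a graph if it lies on no cycle.

A set $S\subseteq V$ is **active** if it contains exactly one node of some demand that has already arrived.

Each edge $zy$ of a forest $F$ gives two **half-edges**: $(z,y)$ at $z$ and $(y,z)$ at $y$. The **branch** of $(z,y)$ is the component of $F-zy$ that contains $y$. If $F$ connects all arrived demands, then this branch is active exactly when $zy$ lies on the $F$-path of one of them.

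We need two standard facts. The first is the usual lower bound for this problem, and it is our only use of feasibility.

**Lemma 2.1.** *If $b$ is feasible, then for every $P\subseteq V$ the graph $G-P$ has at most $b(P)$ active components.*

*Proof.* Take a Steiner forest obeying $b$. It has an edge leaving each active component, and that edge ends in $P$. These edges are distinct. ∎

**Lemma 2.2.** *Let $F$ be a forest and $Q\subseteq V$. At most $2|Q|$ half-edges at nodes of $Q$ have a branch that meets $Q$.*

*Proof.* Let $F'$ be the union of all $F$-paths between distinct nodes of $Q$. The half-edges in question are those of $F'$ at nodes of $Q$. The sum of $\deg_{F'}(v)-2$ over the nodes on these paths is at most zero, and each such node outside $Q$ contributes a nonnegative term. ∎

## 3 Our Framework

Fix bounds $b:V\to\mathbb Z_{\ge1}$ and a number $\delta\in(0,1]$. Let $b_0:=\min_v b(v)$, and define
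$$\rho:=1+\delta,\qquad \lambda:=\rho^2\Big(1+\frac{400}{\delta^2b_0}\Big),\qquad k(v):=\lceil\lambda\,b(v)\rceil .\tag{1}$$
The **gap** $g$ is the least integer with $\rho^g\ge100/\delta^2$. Thus
$$100/\delta^2\le\rho^g<100\rho/\delta^2 .\tag{2}$$

**Theorem 3.1.** *Suppose that $b$ is feasible. There is a deterministic algorithm that receives the demands one at a time and, after each, holds a forest $F$ that connects all arrived demands and satisfies $\deg_F(v)\le k(v)$ for all $v$. On the first $q$ demands it deletes $O(q/\delta^2)$ edges and spends $\tilde O(m/\delta+q)$ time.*

**Proof of Theorem 1.1.** Set $\delta:=\epsilon/7$, so that $\rho^3\le1+\epsilon$. Apply Theorem 3.1 with $b\equiv\Delta^\star$. The degrees are at most $\rho^2\Delta^\star+400\rho^2/\delta^2+1$, which is $(1+\epsilon)\Delta^\star+O(1/\epsilon^2)$. Appendix A removes the assumption that $\Delta^\star$ is known. ∎

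**Proof of Theorem 1.2.** Again set $\delta:=\epsilon/7$. For uniform $b$, the calculation above applies. Otherwise, replace each $b(v)$ by $\max\{b(v),\lceil400/\delta^3\rceil\}$. The new bounds are feasible and give $\lambda\le\rho^3\le1+\epsilon$. Now apply Theorem 3.1. ∎

The rest of the paper proves Theorem 3.1.

## 4 Basic Building Blocks

**Definition 4.1.** A **configuration** consists of a forest $F\subseteq E$ and an integer **level** $\ell(v)\ge0$ for every node. It determines the following objects.

1. The set $P_t:=\{v:\ell(v)\ge t\}$, for each integer $t$. In particular, $P_t=V$ for $t\le0$.
2. The edge weights $w(uv):=0$ for $uv\in F$, and $w(uv):=1+\max\{\ell(u),\ell(v)\}$ otherwise.
3. The graph $H_t:=F\cup E(G-P_t)$, for each $t\ge0$. It consists of the edges of weight at most $t$.
4. The minimum spanning tree $T$ of $G$ under $w$, with ties broken by a fixed order of the edges. It contains $F$.

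Edges enter $F$ only through the following subroutine.

> **Connect$(a,a')$.** Insert into $F$ all edges of the $T$-path from $a$ to $a'$ that are not already in $F$.

**Lemma 4.2.** *A call to Connect$(a,a')$ has the following properties, for every $t\ge0$.*

1. *$F$ remains a forest. The call joins a sequence of distinct trees of $F$ into one. The first and last of these trees each receive at most one endpoint of a new edge, and every other tree receives two.*
2. *If $a$ and $a'$ were connected in $H_t$, then no new edge is incident on $P_t$.*
3. *Every bridge of $H_t$ remains a bridge of $H_t$. Every new edge incident on $P_t$ is a bridge of $H_t$ after the call.*

*Proof.* The new forest is contained in $T$. Each tree of $F$ is a subtree of $T$, so its intersection with the $T$-path is a subpath or empty. This gives Property 1.

Since $T$ is a minimum spanning tree, its edges of weight at most $t$ span every component of $H_t$. If $a$ and $a'$ lie in one such component, their $T$-path has only edges of weight at most $t$. This gives Property 2.

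It also follows that the edges of $T$ of weight above $t$ form a forest once the components of $H_t$ are contracted. The call adds to $H_t$ exactly the new edges incident on $P_t$, and these are among the edges of weight above $t$. So none of them lies on a cycle of the enlarged graph, which gives Property 3. ∎

## 5 Our Algorithmic Template

### 5.1 Description of the Algorithm

A node $v$ is **overloaded** if $\deg_F(v)>k(v)$. Half-edges can be **marked**, and both half-edges of a newly inserted edge are unmarked. Initially $F=\emptyset$ and all levels are zero. An arriving demand $\{s,s'\}$ is handled as follows.

> **Inject.** Call Connect$(s,s')$.
>
> **While** some node is overloaded, let $z$ be an overloaded node of minimum level, let $t:=\ell(z)$, and perform one of the following steps.
>
> - **Raise.** If all half-edges at $z$ are marked, increase $\ell(z)$ by one and erase the marks at $z$.
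> - Otherwise, take an unmarked half-edge $(z,y)$, let $S$ be its branch, and apply the first rule that fits.
>   1. **Mark.** If $S$ meets $P_{t-g}$, mark $(z,y)$.
>   2. **Drop.** If $S$ is not active, delete $zy$ from $F$.
>   3. **Mark.** If $zy$ is a bridge of $H_t$, mark $(z,y)$.
>   4. **Push.** Delete $zy$ from $F$, and then call Connect$(z,y)$.

A **step** is one injection, raise, mark, drop or push. Drops and pushes are called **deletions**. We say that such a deletion is *made by $z$ at level $t$*, and that $S$ is its *detached branch*.

Because Rule 1 has priority, we have the following.

**Observation 5.1.** *The detached branch of a deletion at level $t$ contains only nodes of level less than $t-g$. In particular, $t>g$.*

### 5.2 Correctness

**Lemma 5.2.** *The algorithm has the following properties.*

1. *Between steps, $F$ is a forest that connects all arrived demands.*
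2. *A push at level $t$ inserts no edge incident on $P_t$.*
3. *We always have $\deg_F(v)\le k(v)+2$.*
4. *Just after a step, every edge inserted by that step lies on the $F$-path of an arrived demand.*
5. *If an edge of $F$ is a bridge of $H_t$, it stays a bridge of $H_t$ for as long as it stays in $F$.*

*Proof.* (1) A dropped edge lies on the path of no demand, and a push reconnects the two parts that it separates.

(2) Rule 3 did not apply, so $z$ and $y$ are connected in $H_t$ after $zy$ is deleted. Apply Lemma 4.2(2).

(3) A call to Connect raises each degree by at most two, and it adds edges only at nodes that are not overloaded. For an injection, this is because no node is overloaded. For a push, it follows from (2) and the minimality of $\ell(z)$.

(4) For an injection, use the new demand. For a push, some demand has one node on each side of the deleted edge, and its new path uses every inserted edge.

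(5) Raises and edge deletions add no edge to $H_t$. Calls to Connect are covered by Lemma 4.2(3). ∎

Whenever the while loop ends, $F$ therefore meets the connectivity and degree requirements of Theorem 3.1. It remains to bound the work.

# Part II: Analysis and Implementation

## 6 Analysis

**Roadmap.** We first state the main bound, Lemma 6.1, and the two inequalities behind it. Section 6.1 derives the bound from the inequalities. Sections 6.2 and 6.3 prove them.

Assume that $b$ is feasible. Fix any moment between two steps and call it the **final moment**. We do not assume that the while loop has ended by then. The symbols $F$, $P_t$ and $H_t$ refer to the configuration at whatever time is under discussion, and the superscript "fin" refers to the final moment. Levels never decrease, so $P_t\subseteq P_t^{\rm fin}$ at all earlier times.

All of the following quantities are measured up to the final moment.

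- $q$ is the number of arrived demands, and $d$ is the number of deletions.
- $n_t:=|P_t^{\rm fin}|$ and $\beta_t:=b(P_t^{\rm fin})$. Note that $n_t\le\beta_t/b_0\le\beta_t$.
- $r_t$ is the number of deletions at level $t$, and $R_t:=\sum_{j>t+g}r_j$.
- $J_t$ is the number of injections that insert an edge incident on the then-current set $P_t$.

By Observation 5.1, we have $d=R_0$, and **every deletion whose detached branch meets $P_t$ is counted in $R_t$**.

**Lemma 6.1.** *The following bounds hold.*

1. *$\beta_t\le\rho^{\,g+1-t}\beta_1$ for all $t\ge1$.*
2. *Every level is at most $g+1+\log_\rho(2m)$, and $d\le64m/\delta$.*
3. *$d=O(q/\delta^2)$.*

The first inequality says that a cascade of deletions multiplies only across a gap of $g$ levels.

**Lemma 6.2.** *For all $t\ge1$, we have $J_t\le\min\{q,2\beta_t\}$ and $r_t\le4n_t+2J_t+2R_t$.*

The second says that, up to two error terms, the sets $P_t$ expand by a factor $\lambda$ from one level to the level below.

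**Lemma 6.3.** *For all $t\ge g+2$, we have $\lambda\beta_t\le\beta_{t-1}+3n_{t-1-g}+2R_{t-1}$.*

### 6.1 Concluding Lemma 6.1

For $\gamma>1$, let $\theta(\gamma):=\sum_{j>g}\gamma^{-j}=\gamma^{-g}/(\gamma-1)$.

**Claim 6.4.** *Suppose that $\theta(\gamma)\le1/4$ and that $4n_t+2J_t\le Z\gamma^{-t}$ for all $t\ge1$. Then $R_t\le2Z\,\theta(\gamma)\,\gamma^{-t}$ for all $t\ge0$.*

*Proof.* Only finitely many $r_t$ are nonzero. We show by downward induction that $r_t\le2Z\gamma^{-t}$ for $t\ge1$. If this holds at all levels above $t$, summing gives the stated bound on $R_t$. For $t\ge1$, Lemma 6.2 then gives $r_t\le(1+4\theta(\gamma))Z\gamma^{-t}\le2Z\gamma^{-t}$. ∎

**Proof of Part 1.** Let $M:=\max_{t\ge1}\rho^t\beta_t$, and assume that $M>0$, as otherwise there is nothing to prove. We have $4n_t+2J_t\le8\beta_t\le8M\rho^{-t}$. By (2), we also have $\theta(\rho)\le\delta/100$. Claim 6.4 gives
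$$R_t\le16M\,\theta(\rho)\,\rho^{-t}\le\frac{\delta}{6}\,M\rho^{-t}\qquad(t\ge0).\tag{3}$$

Suppose that the maximum defining $M$ is attained at some $t\ge g+2$. Divide the inequality of Lemma 6.3 by $\beta_t=M\rho^{-t}$. Using (3) and then (2), we get
$$\lambda\le\rho+\frac{3\rho^{g+1}}{b_0}+\frac{\delta\rho}{3}\le\rho^2+\frac{300\rho^2}{\delta^2b_0}.$$
This contradicts (1). So the maximum is attained at some $t\le g+1$, and $M\le\rho^{g+1}\beta_1$. ∎

**Proof of Part 2.** Every node $v\in P_1^{\rm fin}$ was once overloaded, so $b(v)<\deg_G(v)$. Hence $\beta_1\le2m$. If some node has level $t\ge1$, then $\beta_t\ge1$, and Part 1 bounds $t$. Finally, (3) gives
$$d=R_0\le16\rho^{g+1}\beta_1\cdot\frac{\rho^{-g}}{\delta}\le\frac{64m}{\delta}.\qquad∎$$

**Proof of Part 3.** Let $\gamma:=\sqrt\rho$. Then $\gamma-1\ge0.4\delta$ and $\gamma^{-g}\le\delta/10$, so $\theta(\gamma)\le1/4$. Part 1 and the inequality $\beta_t\le\beta_1$ give
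$$n_t\le\gamma^{g+1-t}\,\frac{\beta_1}{b_0},\qquad J_t\le\sqrt{2q\beta_t}\le\gamma^{g+1-t}\sqrt{2q\beta_1}.$$
Apply Claim 6.4 with $Z:=\gamma^{g+1}(4\beta_1/b_0+3\sqrt{q\beta_1})$. Since $2\gamma/(\gamma-1)\le8/\delta$, we obtain
$$d\le\frac{32\beta_1}{\delta b_0}+\frac{24\sqrt{q\beta_1}}{\delta}.\tag{4}$$

Next we bound $\beta_1$. Consider a node that belongs to no demand and is incident on no deleted edge. It receives edges only as an inner node of a Connect path, so it is never a leaf. Thus $F^{\rm fin}$ has at most $2q+2d$ leaves. In any forest, $\sum_v\max\{\deg(v)-2,0\}$ is at most the number of leaves. So the final degrees on $P_1^{\rm fin}$ sum to at most $2n_1+2q+2d$.

Each node of $P_1^{\rm fin}$ was once overloaded, and each deletion lowers two degrees by one. Therefore
$$\lambda\beta_1\le2n_1+2q+4d.$$
Substituting (1) and (4), and using $\delta\le1$, we get
$$\beta_1+\frac{270\,\beta_1}{\delta^2b_0}\le2q+\frac{96\sqrt{q\beta_1}}{\delta}.$$
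This implies $\beta_1=O(q/\delta^2)$. The right-hand side is then $O(q/\delta^2)$, and so is each term on the left. By (4), $d=O(q/\delta^2)$. ∎

### 6.2 A Potential Function for Deletions: Proving Lemma 6.2

Fix $t\ge1$.

**Number of Injections.** Clearly $J_t\le q$. Partition $V$ into *classes*: the single nodes of $P_t^{\rm fin}$ and the components of $G-P_t^{\rm fin}$. Each class is connected in $H_t$ at all times up to the final moment.

By Lemma 4.2(2), a demand counted in $J_t$ has its two nodes disconnected in $H_t$ when it arrives. All earlier demands are connected in $F\subseteq H_t$ at that time. Hence the demands counted in $J_t$, viewed as edges between classes, form a forest. Indeed, the latest demand on a cycle or loop would have been connected in $H_t$ on arrival.

Every class incident on an edge of this forest is active. By Lemma 2.1 there are at most $n_t+\beta_t$ active classes, so $J_t\le2\beta_t$.

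**The Potential.** Let $N$ be the number of trees of $F$ that meet $P_t$, and define
$$X:=\sum_{v\in P_t}\max\{\deg_F(v)-k(v),\,0\},\qquad\Phi:=X+2N.$$
The potential $\Phi$ is initially zero and is never negative. We examine each kind of step. Marks do not affect it.

*Raises.* Only a node entering $P_t$ matters. It increases $X$ by at most two, by Lemma 5.2(3), and it increases $N$ by at most one. The total increase in $\Phi$ over all raises is at most $4n_t$.

*Injections.* A call to Connect that inserts no edge incident on $P_t$ cannot increase $\Phi$. Otherwise, suppose that it joins $j\ge1$ trees that meet $P_t$, possibly along with other trees. By Lemma 4.2(1), $X$ grows by at most $2j$, while $N$ drops by $j-1$. So $\Phi$ grows by at most two. The total increase over all injections is at most $2J_t$.

*Deletions at a level $i\le t$.* The detached branch avoids $P_t$, so removing the edge leaves $N$ unchanged. A subsequent call to Connect inserts no edge incident on $P_t$, by Lemma 5.2(2). Thus $\Phi$ does not grow. If $i=t$, then $\Phi$ drops by at least one, because the deleting node lies in $P_t$ and is overloaded.

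*Deletions at a level $i>t$.* Removing the edge lowers $X$ by at least one. It increases $N$ by at most one, and only if the deletion is counted in $R_t$.

Suppose that a call to Connect follows and joins $j$ trees that meet $P_t$. The tree of the deleting node is one of them. It comes first in the sequence, so it receives only one new endpoint. The call therefore increases $\Phi$ by at most $(2j-1)-2(j-1)=1$.

Overall, the step increases $\Phi$ by at most two if it is counted in $R_t$, and does not increase $\Phi$ otherwise.

**Conclusion.** Summing over all steps gives $0\le4n_t+2J_t+2R_t-r_t$. ∎

### 6.3 Geometric Expansion via Stable Tails: Proving Lemma 6.3

Fix $t\ge g+2$, and write $Q:=P_{t-1-g}$. This set grows over time and always contains $P_{t-1}$. Let $\mathcal A$ be the set of half-edges of $F^{\rm fin}$ at nodes of $P_t^{\rm fin}$. We bound $|\mathcal A|$ from below and from above.

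**Claim 6.5.** *We have $|\mathcal A|\ge\lambda\beta_t-R_t$.*

*Proof.* Consider the deficit $\sum_{z\in P_t}\max\{k(z)-\deg_F(z),0\}$. A node is overloaded when it enters $P_t$, and also when it makes a deletion, so it acquires no deficit in either event. The deficit can grow only when a deletion removes an edge whose *other* endpoint lies in $P_t$, and then it grows by at most one. That endpoint belongs to the detached branch, so the deletion is counted in $R_t$. ∎

#### 6.3.1 Stable Tails

A half-edge is a **tail** at a given moment if its branch avoids $Q$.

We give each $(z,y)\in\mathcal A$ a **certification moment**. Consider the last insertion of $zy$ into $F$.

- If $z$ was already in $P_t$ at that insertion, use the moment just after the inserting step.
- Otherwise, $zy$ was present when $z$ rose from level $t-1$ to level $t$, so $(z,y)$ carried a mark then. Use the moment at which that mark was set.

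In both cases, $z\in P_{t-1}$ and $zy\in F$ from the certification moment until the final moment.

**Observation 6.6.** *If $(z,y)\in\mathcal A$ is a tail at its certification moment, then at that moment its branch is active and $zy$ is a bridge of $H_{t-1}$.*

*Proof.* In the first case, use Lemma 5.2(4) and Lemma 4.2(3). In the second case, the mark was set at level $t-1$. Rule 1 does not apply to a tail, so the mark was set by Rule 3, after Rule 2 had failed. ∎

**Definition 6.7.** A half-edge in $\mathcal A$ is **stable** if it is a tail at every moment between steps, from its certification moment to the final moment.

#### 6.3.2 Counting the Unstable Half-Edges

**Claim 6.8.** *At most $2n_{t-1-g}+R_{t-1}$ half-edges in $\mathcal A$ are not stable.*

*Proof.* By Lemma 2.2, at most $2n_{t-1-g}$ members of $\mathcal A$ fail to be tails at the final moment. Every other unstable member $(z,y)$ changes from a non-tail to a tail in some step after its certification. At that time $z\in P_{t-1}$. We show that such a step is counted in $R_{t-1}$, and that it changes at most one half-edge in this way.

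Raises only enlarge $Q$, and insertions only enlarge branches. So the step is a deletion, and the branch of $(z,y)$ loses all its nodes of $Q$ when the edge is removed. Say that the deletion is made by $u$, removes $uu'$, and has detached branch $S\ni u'$. The edge $uu'$ must lie inside the branch of $(z,y)$.

Suppose that $z\notin S$. Then the branch of $(z,y)$ loses exactly $S$, and it keeps $u$. Since $S$ must meet $Q=P_{t-1-g}$, Observation 5.1 gives $\ell(u)>t-1$. Hence $u\in Q$, a contradiction.

So $z\in S$. As $z\in P_{t-1}$, the deletion is counted in $R_{t-1}$. Moreover, just after the removal, the branch of $(z,y)$ contains $u'$ and avoids $Q$.

Now suppose that two half-edges $(z_1,y_1)$ and $(z_2,y_2)$ change in this step. Different half-edges at one node have disjoint branches, so $z_1\ne z_2$. Since $z_2\in Q$, it lies outside the branch of $(z_1,y_1)$. The path in $S$ from $u'$ to $z_2$ therefore passes through $z_1$. By symmetry, the path from $u'$ to $z_1$ passes through $z_2$. This is impossible in a tree. ∎

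#### 6.3.3 Counting the Stable Half-Edges

**Claim 6.9.** *If $(z,y)$ is stable, then at the final moment $zy$ is a bridge of $H_{t-1}$, and $y$ lies in an active component of $G-P_{t-1}$.*

*Proof.* By Observation 6.6 and Lemma 5.2(5), the edge $zy$ is a bridge of $H_{t-1}$ from the certification moment onward. At that moment there is a demand $\{s,s'\}$ with $s$ inside the branch of $(z,y)$ and $s'$ outside it.

The bridge $zy$ lies on the $F$-path from $s$ to $s'$. Hence every $s$–$s'$ path in $H_{t-1}$ passes through $z\in P_{t-1}$. In particular, no component of $G-P_{t-1}$ contains both $s$ and $s'$. This remains true later, because $P_{t-1}$ only grows.

By stability, the branch is always a connected set that avoids $P_{t-1}$. So whenever it contains $s$, it does not contain $s'$.

We show by induction over the steps that $s$ stays in the branch. This is clear unless the step deletes an edge of the $F$-path from $y$ to $s$. Such an edge lies on the path of $\{s,s'\}$, so the step is a push. The edge also lies inside the branch, so the pushing node has level below $t-1$.

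By Lemma 5.2(2), this push inserts only edges that were already in $H_{t-1}$. The new forest is thus a subgraph of the old $H_{t-1}$, in which the bridge $zy$ separates $s$ from $s'$, with $s$ on the side of $y$. The new forest still connects $s$ to $s'$. So its path from $s$ reaches $y$ and then crosses to $z$, and $s$ is still in the branch.

At the final moment, the branch lies in one component of $G-P_{t-1}$. That component contains $y$ and $s$ but not $s'$, so it is active. ∎

**Claim 6.10.** *At most $n_t+\beta_{t-1}$ half-edges in $\mathcal A$ are stable.*

*Proof.* Work at the final moment, and contract each component of $G-P_{t-1}$. These components are connected subgraphs of $H_{t-1}$. By Claim 6.9, the stable half-edges give distinct bridges of the contracted graph, so they form a forest. Each joins a node of $P_t$ to an active component. By Lemma 2.1, they span at most $n_t+\beta_{t-1}$ nodes. ∎

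#### 6.3.4 Putting Everything Together

Claims 6.5, 6.8 and 6.10 give
$$\lambda\beta_t-R_t\le|\mathcal A|\le2n_{t-1-g}+R_{t-1}+n_t+\beta_{t-1}.$$
Since $n_t\le n_{t-1-g}$ and $R_t\le R_{t-1}$, Lemma 6.3 follows. ∎

## 7 Running Time Analysis: Implementation Details

### 7.1 Main Data Structures

We use two known deterministic results.

**Lemma 7.1** ([HLT01]). *Starting from an empty graph on $n$ nodes, one can maintain a minimum spanning forest under edge insertions and deletions in $O(\log^4n)$ amortized time per update. One can also support these updates together with connectivity queries in $O(\log^2n)$ amortized time per operation.*

**Lemma 7.2** ([AHLT05]). *One can maintain a forest with node and edge weights in $O(\log n)$ time per operation. The operations are linking two trees, cutting an edge, changing a weight, finding a heaviest edge on a path, and finding the largest node weight in a tree.*

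We maintain the following structures.

- **The tree $T$**, using Lemma 7.1. A weight change is a deletion followed by an insertion. Each update changes $O(1)$ edges of the minimum spanning forest, and we copy these changes into a structure from Lemma 7.2.
- **The forest $F$**, using Lemma 7.2, with the levels as node weights.
- **A connectivity structure** for $F$ together with one extra path of length two between the nodes of each arrived demand. Using union–find, we omit demands implied by earlier ones. This does not change which sets are active, and it leaves fewer than $n$ extra paths.
- **A priority queue** of the overloaded nodes, keyed by level, and a list of the unmarked half-edges at each node.

Initialization takes $\tilde O(m)$ time.

### 7.2 Implementing a Step

**Connect.** While a heaviest edge on the $T$-path has positive weight, insert it into $F$ and set its weight to zero. Lowering the weight of a tree edge does not change $T$. The call takes $\tilde O(1)$ amortized time, plus $\tilde O(1)$ per inserted edge.

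**Rule 1.** Cut $zy$ in the structure for $F$, read the largest level in the tree of $y$, and relink.

**Rule 2.** Temporarily remove $zy$ from the connectivity structure. The branch is active exactly when $z$ and $y$ remain connected. Indeed, only a demand path can leave the branch, and such a path returns to the other part of the same tree of $F$.

**Rule 3.** Temporarily give $zy$ the weight it would have outside $F$, which exceeds $t$. Then $zy$ is a bridge of $H_t$ exactly when the new $T$-path from $z$ to $y$ has an edge of weight above $t$.

**Raise.** Update the weights of the edges incident on $z$, in $\tilde O(\deg_G(z))$ amortized time.

### 7.3 Total Time

Fix any final moment. By Lemma 6.1(2), all levels are at most $L:=g+1+\log_\rho(2m)=\tilde O(1/\delta)$, and $d=O(m/\delta)$.

- Raises cost $\tilde O(mL)$ in total.
- At most $n-1+d$ edges are inserted, because $F$ is a forest.
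- Every mark is erased by a raise, disappears with a deleted edge, or survives to the final moment. So there are at most $2m(L+1)+2d$ marking steps.
- There are $q$ injections and $d$ deletions.

The total time is $\tilde O(m/\delta+q)$. This bound holds at every moment, so each while loop terminates. Together with Lemma 5.2 and Lemma 6.1(3), this proves Theorem 3.1. ∎

## Appendix A: Running Without the Value of $\Delta^\star$

We may assume that there is at least one demand, so $1\le\Delta^\star\le n$. For an integer $j\in[1,n]$, run the algorithm with $b\equiv j$. Abandon the run if a level exceeds $L$ or the number of deletions exceeds $64m/\delta$. The count in Section 7.3 shows that every run takes $\tilde O(m/\delta+q)$ time.

By Lemma 6.1(2), no run with $j\ge\Delta^\star$ is abandoned. Lemma 5.2 does not use feasibility, so every completed run returns a Steiner forest of maximum degree at most $\rho^2j+400\rho^2/\delta^2+1$.

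Binary search finds, in $O(\log n)$ runs, a value $j$ whose run completes and such that either $j=1$ or the run for $j-1$ is abandoned. In both cases $j\le\Delta^\star$. The forest from this run proves Theorem 1.1.
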